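\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}
\usepackage[lmargin=31mm,rmargin=31mm,bmargin=31mm,tmargin=31mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\let\leq\leqslant
\let\geq\geqslant
\let\subset\subseteq

\title{Making Octants and Convex Polygons Colorful with Linearly Many Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We show that for every convex polygon $Q$, every finite planar point set has a $k$-coloring in which all $k$ colors appear in each homothet of $Q$ with at least $C_Q\,k$ points. The dependence on $k$ is optimal. The best earlier bounds were $O(k^{4.09})$ for triangles and $O(k^{8.75})$ for parallelograms, and for all other convex polygons no bound was known even for $k=2$. Polygons are the only planar convex bodies for which a bound exists. We also obtain a linear bound for octants in $\R^3$, and hence for the decomposition of multiple coverings by homothetic triangles.
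\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal B$ be a family of subsets of $\R^d$, called {\em ranges}. Given a point set colored with $k$ colors, we say that a range is {\em colorful} if every color appears in it. We write $p(k)$ for the least $m$ such that every finite point set has a $k$-coloring in which all ranges with at least $m$ points are colorful, and $p(k)=\infty$ if there is no such $m$. Determining $p(k)$ is the {\em primal} problem. In the {\em dual} problem, or {\em covering decomposition}, one colors a finite collection of ranges, and every point that is covered $m$ times has to be covered in every color.

Two kinds of ranges appear in this paper. A {\em homothet} of a planar convex body $Q$ is a set $\lambda Q+u$ with $\lambda>0$ and $u\in\R^2$. An {\em octant} is a set $O(a)=\{u\in\R^3: u\leq a\}$, where points are compared coordinatewise. For both kinds $p(k)\geq k$, so a linear upper bound is the best one can hope for. We prove such a bound for octants, and for the homothets of every planar convex body for which $p(2)$ is finite.

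\subsection{Previous works.}

The subject goes back to Pach~\cite{Pa80,Pa86}, and a recent account is the survey~\cite{Survey}. For {\em translates} of a convex polygon, P\'alv\"olgyi and T\'oth~\cite{PT10} proved that $p(2)$ is finite, and Gibson and Varadarajan~\cite{GV11} that $p(k)=O(k)$. Linear bounds are also known for bottomless rectangles~\cite{A13} and for several related families~\cite{PU24}.

Keszegh and P\'alv\"olgyi~\cite{KP12} proved that $p(2)$ is finite for octants, and so for homothets of a triangle. The first polynomial bound for homothets of a triangle, $p(k)\leq 144k^8$, is due to Cardinal, Knauer, Micek, and Ueckerdt~\cite{CKMU13}, who then gave a polynomial bound for octants~\cite{CKMU14}. The exponents were lowered in~\cite{KP14,KP15}, to the values in Table~\ref{tab:summary}. Whether these bounds can be made linear is asked, for instance, in~\cite{AKV17}.

Ackerman, Keszegh, and Vizer~\cite{AKV17} obtained a polynomial bound for homothets of a parallelogram. For the remaining convex polygons, three colors are known to avoid large monochromatic homothets~\cite{KP19}, but the finiteness of $p(2)$ has been open~\cite{AKV17,Survey}. On the negative side, $p(2)=\infty$ for disks~\cite{PTT05} and for other convex bodies under smoothness or strict convexity assumptions~\cite{PP16,DP22}. The dual problem has no finite bound for homothets of any convex polygon with at least four sides~\cite{Ko15}.

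\begin{table}[!ht]
\footnotesize\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c||c|c|}
\hline
Ranges & previously & this paper\\
\hline\hline
homothets of a triangle & $O(k^{4.09})$~\cite{CKMU13,KP14,KP15} & $\Theta(k)$\\
\hline
octants; homothets of a triangle (dual) & $O(k^{5.09})$~\cite{CKMU14,KP15} & $\Theta(k)$\\
\hline
homothets of a parallelogram & $O(k^{8.75})$~\cite{AKV17} & $\Theta(k)$\\
\hline
homothets of any other convex polygon & open for $k=2$ & $\Theta(k)$\\
\hline
homothets of any other planar convex body & $\infty$ in special cases~\cite{PTT05,PP16,DP22} & $\infty$\\
\hline
\end{tabular}
\vspace{2ex}
\caption{\label{tab:summary}Bounds on $p(k)$ for $k\geq2$.}
\end{table}

\subsection{Our Results.}

\begin{theorem}\label{th:octants}
For every positive integer $k$, every finite set $P\subset\R^3$ has a $k$-coloring in which each octant with at least $10^{16}k$ points of $P$ is colorful.
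\end{theorem}

\begin{corollary}\label{cor:triangles}
Let $T$ be a triangle. Then $p(k)\leq 10^{16}k$ for the homothets of $T$. Moreover, every finite family of homothets of $T$ can be $k$-colored so that each point covered at least $10^{16}k$ times is covered in all $k$ colors.
\end{corollary}

\begin{theorem}\label{th:polygons}
For every convex polygon $Q$ there is a constant $C_Q$ with the following property. For every positive integer $k$, every finite set $P\subset\R^2$ has a $k$-coloring in which each homothet of $Q$ with at least $C_Q\,k$ points of $P$ is colorful.
\end{theorem}

\begin{theorem}\label{th:bodies}
If a planar convex body $Q$ is not a polygon, then $p(k)=\infty$ for the homothets of $Q$ and all $k\geq 2$.
\end{theorem}

Up to constant factors, this settles the three problems at the end of~\cite{CKMU13}, on primal triangles, dual triangles, and squares. We have not tried to optimize the constants. The upper bounds rely on the following three published results.

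\begin{enumerate}[(A)]
\item For octants, $p(2)\leq 9$ (Keszegh and P\'alv\"olgyi~\cite{KP15}). The same bound follows for homothets of a triangle.
\item For homothets of a parallelogram, $p(2)\leq 215$ (Ackerman, Keszegh, and Vizer~\cite{AKV17}).
\item If $T$ is a triangle or a parallelogram and $R\subset T$ is a set of $r$ points, then $T$ is the union of at most $2r+2$ homothets of $T$, none of which has a point of $R$ in its interior (Keszegh and P\'alv\"olgyi~\cite{KP14}).
\end{enumerate}

The earlier polynomial bounds~\cite{CKMU13,CKMU14,KP14} combine a $2$-coloring with a covering statement such as~(C). They do so $\log_2 k$ times and lose a constant factor each time. We borrow this step, but apply it only a bounded number of times, in order to divide the points into a few classes that each have a constant share of every large range. Each class is then colored with all $k$ colors, by a rule designed for one direction or one corner.

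A finite point set has finitely many intersections with ranges, and each of them is realized by a range with none of the points on its boundary. These intersections survive a small perturbation. We may therefore assume general position whenever convenient, and the upper bounds also hold for multisets.

\section{Proof for octants}

In this section no two points share a coordinate. The first, second, and third coordinates of $p$ are $x(p)$, $y(p)$, and $z(p)$. Chains and antichains refer to the coordinatewise order. The intersection of two octants is an octant, and an octant with at least $m$ points of a set contains an octant with exactly $m$ of them. For $i\in\{1,2,3\}$ we let
\[
\Pi_i(p)=\{u\in\R^3: u_l\leq p_l \text{ for both indices } l\neq i\}.
\]
Of any two points, one is larger in at least two coordinates. If this point is $p$, then the other lies in some $\Pi_i(p)$. Throughout the section, $c=289$.

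\subsection{Two lemmas on dense subsets.}

The covering by $2r+1$ octants in the next proof is from~\cite{CKMU14}.

\begin{lemma}\label{lem:antichain}
Every finite antichain $X$ has a partition into sets $X_0,X_1,X_2,X_3$ such that $|V\cap X_i|\geq |V\cap X|/c-1$ for every octant $V$ and every $i$.
\end{lemma}
\begin{proof}
Color $X$ red and blue according to~(A). Let $R$ be the set of red points in an octant $V$, and let $r=|R|$. We claim that $|V\cap X|\leq 17r+8$.

For $\zeta\in\R$, project the points of $R$ with $z<\zeta$ to the $xy$-plane, and let $F(\zeta)$ be the set of points of that plane that dominate none of these projections. This staircase region is the union of its maximal open quadrants $(-\infty,a)\times(-\infty,b)$, where $a$ and $b$ may be infinite. When $\zeta$ passes a point of $R$, at most two new maximal quadrants appear, so at most $2r+1$ occur altogether. For each such quadrant $D$, let $\zeta_D$ be the least $z$-coordinate of a point of $R$ projecting into $D$, or $\infty$ if there is none. The points of $X$ in $V\cap(D\times(-\infty,\zeta_D))$ are all blue and can be cut out of $X$ by an octant, so there are at most $8$ of them. A blue point $p\in V$ dominates no point of $R$. Hence it projects into a maximal quadrant $D$ of $F(z(p))$, and $z(p)<\zeta_D$. Thus $|V\cap X|\leq r+8(2r+1)$, as claimed.

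The same holds with the colors exchanged. Split both color classes once more in this way. An octant with $r$ points from one of the four parts then has at most $17(17r+8)+8\leq c(r+1)$ points of $X$.
\end{proof}

\begin{lemma}\label{lem:three}
Let $t$ be a positive integer and $X$ a set of $13c^2t$ points. Suppose that $L_1,L_2,L_3\subset X$ satisfy $|V\cap L_i|\geq |V\cap X|/c-2t$ for every octant $V$ and every $i$. Then $|\Pi_i(p)\cap X|\geq 2t$ for some $i$ and some $p\in L_i$.
\end{lemma}
\begin{proof}
Suppose not. Let $Y$ consist of the $6ct$ points of $X$ with smallest $y$-coordinates. Then $|L_1\setminus Y|\geq 13ct-2t-6ct\geq 6ct$. Let $f$ be the point of $L_1\setminus Y$ with largest $z$-coordinate, and let $Z=\{u\in X: z(u)\leq z(f)\}$. Both $Y$ and $Z$ have at least $6ct$ points and are cut out of $X$ by octants, so
\[
|L_2\cap Y|\geq 4t\qquad\text{and}\qquad |L_3\cap Z|\geq 4t.
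\]
Since $Y\cap Z\subset\Pi_1(f)$, we have $|Y\cap Z|<2t$. Hence $U=(L_3\cap Z)\setminus Y$ has more than $2t$ points. Let $g$ be the point of $U$ with largest $x$-coordinate. The points $u\in Y$ with $x(u)\leq x(g)$ lie in $\Pi_3(g)$, so there are fewer than $2t$ of them. Consequently some $p\in L_2\cap Y$ satisfies both $z(p)>z(f)$ and $x(p)>x(g)$. But then $U\subset\Pi_2(p)$, a contradiction.
\end{proof}

\subsection{One round of the coloring.}

We color $P$ in rounds. Under a partial coloring, a point $p$ {\em misses} the colors that do not appear in $O(p)$.

\begin{lemma}\label{lem:round}
Let $1\leq j\leq k$ and $h=\lceil j/(19c)\rceil$. Suppose that $P$ is partially $k$-colored and that every uncolored point misses at most $j$ colors. Then the coloring can be extended to a set $B$ of uncolored points so that
\begin{enumerate}[\rm(a)]
\item every octant with at least $169c^4j$ points of $B$ is colorful, and
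\item every point that remains uncolored misses at most $j-h$ colors.
\end{enumerate}
\end{lemma}

\begin{proof}
Call the points that are already colored {\em old}. For an uncolored point $p$, let $M(p)$ be the set of colors that it misses at the start of the round. These sets are not updated during the round. Note that $q\leq p$ implies $M(p)\subset M(q)$. An uncolored point $p$ is {\em active} if $|M(p)|>j-h$. Put
\[
s=3c(h-1)+1\qquad\text{and}\qquad t=13c^2j,
\]
so that $s\leq t$. Let $B$ be the set of active points $p$ for which $O(p)$ contains at most $s$ active points.

Divide $B$ into {\em layers}, putting $p$ in layer $\ell$ if the longest chain in $B$ with top element $p$ has $\ell$ points. There are at most $s$ layers, and each is an antichain. Applying Lemma~\ref{lem:antichain} to every layer gives a partition $B=B_0\cup B_1\cup B_2\cup B_3$ such that
\begin{equation}\label{eq:dense}
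|V\cap B_i|\geq |V\cap B|/c-\ell\quad\text{for every octant $V$ meeting at most $\ell$ layers.}
\end{equation}
The classes $B_1,B_2,B_3$ will ensure~(a). The class $B_0$ and a final recoloring will ensure~(b).

\medskip\noindent{\em Step 1: coloring $B_1$, $B_2$, and $B_3$.}
We describe the rule for $B_1$. The rules for $B_2$ and $B_3$ are obtained by permuting the coordinates cyclically.

For $p\in B_1$, consider the points $q\in B\cap\Pi_1(p)$ with $x(q)>x(p)$. If there are at least $t$ of them, then the $t$ with smallest $x$-coordinates form the {\em window} $N(p)$, and $\xi(p)$ denotes the largest $x$-coordinate in $N(p)$. Process $B_1$ by increasing $y$-coordinate. A point without a window gets any color. A point $p$ with a window {\em sees} those old points and those previously processed points $u$ of $B_1$ that satisfy
\[
x(u)\leq\xi(p)\qquad\text{and}\qquad y(u)\leq y(p).
\]
The {\em height} of a color is the least $z$-coordinate of a point of that color seen by $p$, or $\infty$ if $p$ sees no such point. We give $p$ a color of maximum height.

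Let $W=O(w)$ be an octant that is not colorful after this step. Call $p\in W\cap B_i$ {\em heavy} if $|W\cap B\cap\Pi_i(p)|\geq 2t$. We claim that
\begin{equation}\label{eq:heavy}
\text{each of $B_1,B_2,B_3$ has at most $j\,|W\cap B|/t$ heavy points.}
\end{equation}

By symmetry it suffices to consider $B_1$. Let $p\in B_1$ be heavy. At most $s\leq t$ points of $B\cap\Pi_1(p)$ have $x$-coordinate at most $x(p)$, because such points lie in $O(p)$. So $p$ has a window, $\xi(p)\leq x(w)$, and $N(p)\subset W$. It follows that every point seen by $p$ with $z$-coordinate at most $z(w)$ lies in $W$. A color absent from $W$ therefore has height greater than $z(w)$, and so does the color given to $p$. In particular, {\em no point of $W$ seen by $p$ has the color of $p$}.

Now fix $q\in W\cap B$ and consider the heavy points $p\in B_1$ with $q\in N(p)$. Each of them sees all old points of $O(q)\subset W$, so its color belongs to $M(q)$. If $p$ and $p'$ are two of them and $y(p')<y(p)$, then $p$ sees $p'$, since $x(p')<x(q)\leq\xi(p)$. So their colors are distinct. Hence $q$ lies in the windows of at most $|M(q)|\leq j$ heavy points. Each of these windows consists of $t$ points of $W\cap B$, and double counting gives~\eqref{eq:heavy}.

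Suppose that $W$ has at least $169c^4j=13c^2t$ points of $B$. After shrinking $W$, we may assume that $X=W\cap B$ has exactly $13c^2t$ points. By~\eqref{eq:heavy}, each class has at most $13c^2j=t$ heavy points. Let $L_i$ be the set of points of $W\cap B_i$ that are not heavy. For any octant $V$, applying~\eqref{eq:dense} to $V\cap W$ gives
\[
|V\cap L_i|\geq |V\cap X|/c-s-t\geq |V\cap X|/c-2t.
\]
By Lemma~\ref{lem:three}, some $L_i$ contains a heavy point, which is absurd. Thus~(a) holds after Step~1.

\medskip\noindent{\em Step 2: coloring $B_0$.}
Call an octant {\em small} if it has at most $s$ points of $B$ and is contained in $O(p)$ for some active point $p$. For distinct $q,q'\in B_0$, draw an arc from $q$ to $q'$ if they lie in a common small octant and $q'\in\Pi_i(q)$ for some $i$. Any two points of $B_0$ in a small octant are then joined by an arc.

Fix $q$ and $i$ such that $q$ has an out-neighbor in $\Pi_i(q)$, and let $q'$ be the one with largest $i$th coordinate. A small octant containing $q$ and $q'$ contains all out-neighbors of $q$ in $\Pi_i(q)$. So there are at most $s-1$ of them, and together with $q$ they lie in $O(p)$ for a single active point $p$. Their sets $M(\cdot)$ all contain $M(p)$, and $M(p)$ contains all but at most $h-1$ colors of $M(q)$.

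Let $M'(q)$ be the intersection of $M(q)$ with the sets $M(q')$ of all out-neighbors $q'$ of $q$. Taking the three values of $i$ together, and using $j>19c(h-1)$, we get
\[
|M'(q)|\geq |M(q)|-3(h-1)\geq j-4(h-1)>18c(h-1)=6(s-1).
\]
All out-degrees are at most $3(s-1)$, so the underlying graph is $6(s-1)$-degenerate. We can thus color $B_0$ greedily so that each $q$ gets a color from $M'(q)$ and adjacent points get different colors.

\medskip\noindent{\em Step 3: recoloring.}
Go through the points $q\in B$ by increasing $x$-coordinate. If $O(q)$ is not colorful and the color of $q$ also appears on another point of $O(q)$, then change the color of $q$ to one that is absent from $O(q)$. An octant containing $q$ contains $O(q)$, so no octant ever loses a color. In particular, (a) remains true. At the end, for every $q\in B$, either $O(q)$ is colorful or no other point of $O(q)$ has the color of $q$.

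\medskip
It remains to check~(b), which is clear for points that are not active. Let $p\notin B$ be active. We may assume that $O(p)$ is not colorful. It is enough to find a point $q\in B\cap O(p)$ such that $h$ colors of $M(q)$ now appear in $O(p)$, because every color that $p$ still misses belongs to $M(q)$, and $|M(q)|\leq j$.

Choose an octant $D\subset O(p)$ with exactly $s$ active points. These points all belong to $B$, and $D$ is small. If they include a chain $q_1<\dots<q_h$, then by Step~3 the colors of $q_1,\dots,q_h$ are distinct and belong to $M(q_1)$, so $q=q_1$ works.

Otherwise $D$ meets at most $h-1$ layers. By~\eqref{eq:dense}, $|D\cap B_0|\geq s/c-(h-1)>2(h-1)$. Any two points of $D\cap B_0$ are joined by an arc, so some $q\in D\cap B_0$ has at least $h-1$ in-neighbors in $D$. In Step~2, the point $q$ and these in-neighbors received distinct colors from $M(q)$. These colors still appear in $D$ after Step~3.
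\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:octants}]
Start with no point colored and $j_1=k$. As long as $j_r>0$, apply Lemma~\ref{lem:round} with $j=j_r$, and set $h_r=\lceil j_r/(19c)\rceil$ and $j_{r+1}=j_r-h_r$. The numbers $h_r$ sum to $k$, so $\sum_r j_r\leq 19ck$. After the last round, uncolored points miss no color. An octant that is not colorful therefore contains no uncolored point, and fewer than $169c^4j_r$ points colored in round $r$. In total it contains fewer than $169\cdot 19\,c^5k<10^{16}k$ points. Color the remaining points arbitrarily.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:triangles}]
We use the reduction of~\cite{KP12}. Let $f\colon\R^2\to\R^3$ be the linear map whose coordinates are the inner products with the outer normals of the three sides of $T$. Every homothet of $T$ has the form $T_a=\{u: f(u)\leq a\}$. The condition $u\in T_a$ is equivalent to $f(u)\in O(a)$, and also to $-a\in O(-f(u))$. Apply Theorem~\ref{th:octants} to the points $f(u)$ for the first statement, and to the points $-a$ for the second.
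\end{proof}

\section{Proof for convex polygons}

We distribute the points among the vertices of $Q$, and color the share of each vertex with respect to a triangle. Reducing a polygon to its corners, and treating the corners two at a time, are ideas from the work on translates~\cite{Pa86,PT10}. For homothets the corners have to be handled at all scales at once, and we achieve this by allowing a constant factor of slack in the radius.

A {\em cone} is a closed convex cone in $\R^2$ with apex at the origin and angle strictly between $0$ and $\pi$. The cone of a convex polygon $Q$ at a vertex $v$ is the one generated by $Q-v$. For a cone $K$, a point $o$, and $r>0$, define the {\em wedge}
\[
K(o,r)=o+\{u\in K:|u|\leq r\}.
\]
For a finite set $P$, let $K[P]$ be the function $(o,r)\mapsto 1+|P\cap K(o,r)|$. It is monotone and subadditive under unions, both in $K$ and in $P$.

For sums $f$ and $g$ of such functions, we write $f\preceq g$ if $f(o,r)\leq\lambda\, g(o,\lambda r)$ for all $o$ and $r$, where the constant $\lambda\geq1$ may depend on the cones under discussion but {\em not on the point sets}. This relation is transitive, and $f\preceq g$ and $f'\preceq g$ imply $f+f'\preceq g$. Two cones $K$ and $K'$ are {\em compatible} if every finite set $P$ has a partition $P=S\cup S'$ with
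\[
K[P]\preceq K[S]\qquad\text{and}\qquad K'[P]\preceq K'[S'].
\]

\begin{lemma}\label{lem:base}
Let $T$ be a triangle or a parallelogram. The cones of $T$ at any two vertices, distinct or not, are compatible.
\end{lemma}
\begin{proof}
We first show that $P$ has a $2$-coloring in which a homothet of $T$ with $r$ points of one color has at most $436(r+1)$ points in all. For this we may assume that no two points lie on a line parallel to a side of $T$. Take the coloring given by~(A) or~(B). By~(C), a homothet with $r$ points of one color is covered by at most $2r+2$ homothets whose interiors avoid that color. Each of these has at most $214$ points in its interior and at most $4$ on its boundary, which gives the bound.

If $K$ is the cone of $T$ at a vertex, then there is a constant $\mu$ such that, for all $o$ and $r$, some homothet $T'$ of $T$ satisfies $K(o,r)\subset T'\subset K(o,\mu r)$. Hence $K[P]\preceq K[S]$ for each of the two color classes $S$.
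\end{proof}

In particular, every cone is compatible with itself.

\begin{lemma}\label{lem:closure}
Let $K,K',K_0,K_1,K_2$ be cones. Each of the following conditions implies that $K$ and $K'$ are compatible.
\begin{enumerate}[\rm(i)]
\item $K=K_1\cup K_2$, and both $K_1$ and $K_2$ are compatible with $K'$.
\item $K=K_0\cup K_1$ and $K'=K_0\cup K_2$, where $K_1$ is compatible with $K'$ and $K_2$ is compatible with $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Partition $P=S_1\cup R$ so that $K_1[P]\preceq K_1[S_1]$ and $K'[P]\preceq K'[R]$. Then partition $R=S_2\cup S'$ so that $K_2[R]\preceq K_2[S_2]$ and $K'[R]\preceq K'[S']$. With $S=S_1\cup S_2$ we have $K'[P]\preceq K'[S']$ and
\[
K[P]\leq K_1[P]+K_2[S_1]+K_2[R]\preceq K[S].
\]

(ii) Partition $P=R\cup R'$ so that $K_0[P]\preceq K_0[R]$ and $K_0[P]\preceq K_0[R']$. Then partition $R=S_1\cup S_1'$ and $R'=S_2\cup S_2'$ so that
\[
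K[R]\preceq K[S_1],\quad K_2[R]\preceq K_2[S_1'],\quad K_1[R']\preceq K_1[S_2],\quad K'[R']\preceq K'[S_2'].
\]
Let $S=S_1\cup S_2$ and $S'=S_1'\cup S_2'$. Since $K_0[R']\leq K_0[P]\preceq K_0[R]\leq K[R]$, we get
\[
K[P]\leq K[R]+K_0[R']+K_1[R']\preceq K[R]+K_1[R']\preceq K[S].
\]
Symmetrically, $K'[P]\preceq K'[R']+K_2[R]\preceq K'[S']$.
\end{proof}

\begin{lemma}\label{lem:opposite}
Let $K$ and $K'$ be cones. If $d\in K$ and $-d\in K'$ for some vector $d\neq 0$, then $K$ and $K'$ are compatible.
\end{lemma}
\begin{proof}
We treat four cases, each using the preceding ones. The last two cover all possibilities.

\smallskip\noindent{\em Case 1: $K$ and $-K'$ have disjoint interiors and a common boundary ray, and their angles sum to at most $\pi$.}
Then $K$ and $K'$ are the cones at the two ends of a side of a triangle, or of a parallelogram if the sum equals $\pi$. Lemma~\ref{lem:base} applies.

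\smallskip\noindent{\em Case 2: $-K\subset K'$.}
Cut $K'$ into $-K$ and at most two further cones. The cones $K$ and $-K$ belong to opposite vertices of a parallelogram, and the further cones are compatible with $K$ by Case~1. Lemma~\ref{lem:closure}(i), with the roles of $K$ and $K'$ exchanged, finishes this case.

\smallskip\noindent{\em Case 3: $K$ and $K'$ have disjoint interiors.}
The two lines bounding $K'$ divide the plane into $K'$, $-K'$, and two lateral cones whose angle is supplementary to that of $K'$. They cut $K$ into at most three cones. A piece inside $-K'$ is compatible with $K'$ by Case~2. Since $K$ contains $d\in-K'$ and avoids the interior of $K'$, a piece inside a lateral cone shares a boundary ray with $-K'$. It is thus compatible with $K'$ by Case~1. Apply Lemma~\ref{lem:closure}(i).

\smallskip\noindent{\em Case 4: the interiors of $K$ and $K'$ intersect.}
Then $K_0=K\cap K'$ is a cone. No cone contains both $d$ and $-d$, so $d\in K\setminus K'$ and $-d\in K'\setminus K$. As $K$ and $K'$ overlap without being nested, the closures $K_1$ of $K\setminus K'$ and $K_2$ of $K'\setminus K$ are cones. Case~3 applies to the pairs $K_1,K'$ and $K,K_2$, and Lemma~\ref{lem:closure}(ii) completes the proof.
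\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:polygons}]
Let $K_1,\dots,K_n$ be the cones of $Q$ at its vertices $v_1,\dots,v_n$. For $i\neq l$ we have $v_l-v_i\in K_i$ and $v_i-v_l\in K_l$, so these cones are pairwise compatible by Lemma~\ref{lem:opposite}.

It follows by induction on the number of cones that there is a partition $P=P_1\cup\dots\cup P_n$ with $K_i[P]\preceq K_i[P_i]$ for all $i$. Indeed, let $R_1,\dots,R_{n-1}$ be such a partition for the first $n-1$ cones. Partition each $R_i=P_i\cup S_i$ so that $K_i[R_i]\preceq K_i[P_i]$ and $K_n[R_i]\preceq K_n[S_i]$, and let $P_n=\bigcup_i S_i$. Then $K_n[P]\leq\sum_i K_n[R_i]\preceq K_n[P_n]$. So there is a constant $\lambda\geq 1$, depending only on $Q$, such that
\begin{equation}\label{eq:share}
1+|P\cap K_i(o,r)|\leq\lambda\bigl(1+|P_i\cap K_i(o,\lambda r)|\bigr)\qquad\text{for all $i$, $o$, and $r$.}
\end{equation}

Let $T_i$ be the triangle spanned by $v_i$ and its two neighbors. Color $P_i$ with $k$ colors by Corollary~\ref{cor:triangles}, applied to $T_i$. Fix $\mu\geq 1$ such that every wedge $K_i(o,r)$ lies in a homothet of $T_i$ contained in $K_i(o,\mu r)$.

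Call a wedge $K_i(o,r)$ {\em safe} if $K_i(o,\lambda\mu r)\subset Q$. Every $u\in Q$ has a neighborhood in $Q$ that lies in a safe wedge:
\begin{itemize}
\item If $u=v_i$, take $K_i(u,r)$ with $r$ small.
\item If $u$ lies in the relative interior of a side with endpoint $v_i$, take $K_i(o,2|u-o|)$, where $o\neq u$ lies on the segment $v_iu$ close to $u$.
\item If $u$ is interior to $Q$, take $K_1(o,2|u-o|)$, where $u-o$ is a short vector in the interior of $K_1$.
\end{itemize}
By compactness, $Q$ is covered by $N$ safe wedges, for some $N$ depending only on $Q$. Each homothet $Q'$ of $Q$ is covered by the images of these wedges.

Suppose that $Q'$ contains at least $N\lambda(10^{16}k+1)$ points of $P$. Then some wedge $K_i(o,r)$ with $K_i(o,\lambda\mu r)\subset Q'$ contains at least $\lambda(10^{16}k+1)$ of them. By~\eqref{eq:share}, the wedge $K_i(o,\lambda r)$ contains at least $10^{16}k$ points of $P_i$. It lies in a homothet of $T_i$ contained in $Q'$. This homothet is colorful, and hence so is $Q'$.
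\end{proof}

\section{Proof for other convex bodies}

We realize the tree hypergraph of Pach, Tardos, and T\'oth~\cite{PTT05}, following their construction for disks. The lemma below replaces the rotations that they use. Recall that a point of a convex body is {\em exposed} if it is the unique maximizer of a linear functional on the body.

\begin{lemma}\label{lem:perturb}
Let $m\geq 1$ and $N\geq 0$. Let $E$ be a set of $mN$ exposed points of a planar convex body $W$, and let $v\notin E$ be another exposed point. Then there are a partition of $E$ into sets $E_1,\dots,E_m$ of size $N$, and maps $\psi_i(u)=\lambda_iu+u_i$ arbitrarily close to the identity, such that $\psi_i(E_i\cup\{v\})$ is disjoint from $\psi_l(W)$ whenever $i\neq l$.
\end{lemma}
\begin{proof}
Choose coordinates so that $v$ is the origin and $W\setminus\{v\}$ lies strictly above the horizontal axis. For $e\in E$, let $f_e$ be a linear functional maximized on $W$ only at $e$. As $f_e(e)>f_e(v)=0$, we may assume that $f_e(e)=1$. The numbers $\varphi_e=f_e(1,0)$ are distinct. Indeed, if $\varphi_e=\varphi_{e'}$ with $e\neq e'$, then $f_e-f_{e'}$ is a multiple of the second coordinate, and yet it is positive at $e$ and negative at $e'$.

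Sort $E$ by $\varphi_e$ and cut it into consecutive blocks $E_1,\dots,E_m$ of size $N$. Choose functions $g_i(\varphi)=a_i\varphi+b_i$ with distinct slopes such that $g_i(\varphi_e)>g_l(\varphi_e)$ for $e\in E_i$ and $l\neq i$. The pieces of a convex piecewise linear function with breakpoints between the blocks will do. For small $\varepsilon>0$, let
\[
\psi_i(u)=(1+\varepsilon b_i)u+(\varepsilon a_i,0).
\]
The body $\psi_l(W)$ meets the horizontal axis only at $(\varepsilon a_l,0)$, so it avoids $\psi_i(v)$ for $i\neq l$. For $e\in E_i$, the maximum of $f_e$ on $\psi_l(W)$ is $1+\varepsilon g_l(\varphi_e)$, which is less than $1+\varepsilon g_i(\varphi_e)=f_e(\psi_i(e))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bodies}]
By Straszewicz's theorem, a convex body is the closed convex hull of its exposed points. Hence $Q$ has infinitely many of them. Fix $m\geq2$, and let $N_m=0$ and $N_d=1+mN_{d+1}$ for $1\leq d<m$. We grow a rooted tree, whose nodes are points of the plane, together with a family of homothets of $Q$. The root has depth~$1$. We maintain the following properties.
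\begin{itemize}
\item Each inner node has $m$ children, and a homothet containing these children and no other node.
\item Each leaf has a homothet containing the nodes on its path to the root and no other node. If the leaf has depth $d$, then $N_d$ exposed points of this homothet are marked as {\em free}, and they lie in no other homothet of the family.
\item No node lies on the boundary of a homothet of the family.
\end{itemize}
Start with $Q$, a root in its interior, and any $N_1$ exposed points.

Consider a leaf of depth $d<m$, with homothet $W$. Let $v$ be one of its free points, and let $E$ consist of the other $mN_{d+1}$. Choose a homothet $R$ with $v$ in its interior, so small that it avoids all nodes, all other free points, and all members of the family except $W$. Apply Lemma~\ref{lem:perturb}, and give the leaf the children $\psi_1(v),\dots,\psi_m(v)$. Replace $W$ by $R$ and the homothets $\psi_i(W)$, the latter with free points $\psi_i(E_i)$. If the maps are close enough to the identity, then the new nodes are interior to $R$ and the first two properties hold. To restore the third, dilate each $\psi_i(W)$ slightly about an interior point, moving its free points along with it.

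Continue until all leaves have depth $m$. Every homothet in the family then contains exactly $m$ nodes. Given a $2$-coloring of the nodes, either the children of some node all have the same color, or we can follow the color of the root down to a leaf. In both cases some homothet with $m$ points is monochromatic. Since $m$ was arbitrary, $p(2)=\infty$, and merging colors shows that $p(k)=\infty$ for all $k\geq2$.
\end{proof}

\section{Open problems}

The constant in Theorem~\ref{th:octants} is surely far from the truth. What is the right constant, for octants or for triangles?

The proof of Theorem~\ref{th:bodies} gives $p(2)>m$ for every convex polygon with at least $N_1$ vertices, so $C_Q$ has to grow with the number of vertices. Our value of $C_Q$ also depends on the shape of $Q$. Can it be bounded in terms of the number of vertices alone?

For homothets of a planar convex body, we have shown that $p(2)<\infty$ implies $p(k)=O(k)$. Does this hold for every hereditary family of hypergraphs? See~\cite{Survey,Pal26} for what is known about this question.

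\end{document}
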